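# Orthonormal needlets and compactly supported orthonormal wavelets on manifolds and metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Localized analysis on the sphere, including the analysis of spin fields, is usually done with redundant frames. We show that the redundancy can be removed. For every Hermitian vector bundle over a closed Riemannian manifold we construct two kinds of orthonormal wavelet bases. The first is band-limited and rapidly decaying, with any prescribed dilation factor $a>1$. The second is compactly supported, with any prescribed finite smoothness. The first construction gives orthonormal Schauder bases of $C(M)$ with optimal growth of frequencies. The second works on every space of homogeneous type and solves a problem of Auscher and Hytönen.

## 1. Introduction

### 1.1. Previous results

On $\mathbb R^d$ there are two basic families of smooth orthonormal wavelets. Meyer's [Me] are band-limited and rapidly decaying. Daubechies' [Da] are compactly supported and of class $C^k$. On curved spaces their role has mostly been played by frames.

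Geller and Mayeli [GM], building on [GMar], constructed nearly tight frames of spin wavelets on $S^2$, which can be taken band-limited or compactly supported. Band-limited localized Parseval frames, called *needlets*, were constructed on spheres by Narcowich, Petrushev and Ward [NPW] and on compact homogeneous manifolds by Geller and Pesenson [GP]. Coulhon, Kerkyacharian and Petrushev [CKP] obtained band-limited localized frames on Dirichlet spaces. Bownik, Dziedziul and Kamont [BDK] obtained smooth Parseval wavelet frames on every Riemannian manifold.

The known bases lack at least one of the Euclidean properties.

- The bases on manifolds of Ciesielski and Figiel [CF] and Dahmen and Schneider [DS] are biorthogonal systems.
- The orthonormal bases on $S^2$ of Roşca and Antoine [RA] come from stereographic projection, so their scales degenerate at a pole.
- Auscher and Hytönen [AH] constructed orthonormal Hölder wavelets with exponential decay on every space of homogeneous type. Hytönen and Tapiola [HT] reached every exponent below $1$ on metric spaces. These constructions give neither bounded support nor bounded spectrum.

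The introduction of [AH] states: "The construction of *boundedly supported* wavelets in this generality remains an open problem." For doubling measures on $\mathbb R^d$, smooth compactly supported frames were recently obtained by Sawyer and Shuang [SS].

### 1.2. New results

Let $M$ be a closed Riemannian manifold of dimension $d\ge1$, and let $\mathcal E\to M$ be a Hermitian vector bundle with a metric connection $\nabla$. Let $L\ge0$ be a self-adjoint second-order differential operator on $\mathcal E$ with smooth coefficients and principal symbol $|\xi|^2\,\mathrm{Id}$. Put
$$D=\sqrt L,\qquad \Pi_\lambda=\mathbf 1_{[0,\lambda]}(D).$$
Examples are the Laplace–Beltrami operator, the Hodge Laplacians, and the spin Laplacian $\Delta_s$ of [GM].

In the next three theorems, each wavelet $\psi_{j,i}$ has a scale $t_j$ and a centre $x_{j,i}$. Every ball of radius $t_j$ contains at most $C$ centres of level $j$, counted with multiplicity. All constants are independent of $j$ and $i$.

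**Theorem A (orthonormal needlets).** *Let $a>1$ and $t_j=a^{-j}$. There is an orthonormal basis $\{\psi_{j,i}\}_{j\ge0}$ of $L^2(M;\mathcal E)$ with the following properties.*

1. *For $j\ge1$, $\psi_{j,i}$ is a linear combination of eigensections of $D$ with eigenvalues in $(a^{j-1},a^{j+1}]$. The $\psi_{0,i}$ span $\operatorname{ran}\Pi_1$.*
2. *For all integers $l,N\ge0$,*
$$|\nabla^l\psi_{j,i}(x)|\le C_{l,N}\,a^{j(l+d/2)}\big(1+a^j\operatorname{dist}(x,x_{j,i})\big)^{-N}.$$

**Theorem B (compact support).** *Let $k\ge0$ be an integer. There are $\delta\in(0,1)$ and an orthonormal basis $\{\psi_{j,i}\}_{j\ge0}$ of $L^2(M;\mathcal E)$ consisting of $C^k$ sections such that, with $t_j=\delta^j$,*
$$\operatorname{supp}\psi_{j,i}\subset B(x_{j,i},Ct_j),\qquad \|\nabla^l\psi_{j,i}\|_\infty\le Ct_j^{-l-d/2}\quad(0\le l\le k),$$
$$|\langle g,\psi_{j,i}\rangle|\le Ct_j^{k+1+d/2}\|g\|_{C^{k+1}}\qquad\big(g\in C^{k+1}(M;\mathcal E)\big).$$

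**Theorem C (the Auscher–Hytönen problem).** *Let $X$ be a metric space with a doubling Borel measure $\mu$, and let $0<\sigma<1$. There are $\delta\in(0,1)$ and real functions $\{\psi_{j,i}\}_{j\in\mathbb Z}$ which, together with a constant function if $\mu(X)<\infty$, form an orthonormal basis of $L^2(\mu)$. With $t_j=\delta^j$ and $\mu_{j,i}=\mu(B(x_{j,i},t_j))$, they satisfy*
$$\operatorname{supp}\psi_{j,i}\subset B(x_{j,i},Ct_j),\qquad \int\psi_{j,i}\,d\mu=0,\qquad \|\psi_{j,i}\|_\infty\le C\mu_{j,i}^{-1/2},$$
$$|\psi_{j,i}(x)-\psi_{j,i}(y)|\le C\mu_{j,i}^{-1/2}\big(\operatorname{dist}(x,y)/t_j\big)^\sigma .$$
*On a quasi-metric space of homogeneous type the same holds for some $\sigma>0$.*

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $D$.

**Corollary D.** *For every $\varepsilon>0$ there is an orthonormal sequence with $p_n\in\operatorname{ran}\Pi_{(1+\varepsilon)\lambda_n}$ which is a Schauder basis of $C(M;\mathcal E)$ and of $L^p(M;\mathcal E)$ for $1\le p<\infty$. For the Laplace–Beltrami operator, $1+\varepsilon$ cannot be replaced by $1+o(1)$.*

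In particular, $C(S^d)$ has an orthonormal Schauder basis of polynomials whose $n$-th element has degree at most $1+\varepsilon$ times that of the $n$-th spherical harmonic. For the circle this is the theorem of Lorentz and Sahakian [LS], which followed work of Privalov [Pr]. For an interval see Skopina [Sk].

To my knowledge, Theorems A and B and Corollary D are new even for scalar functions on $S^2$. For $L=\Delta_s$, Theorems A and B replace the nearly tight frames of [GM] by orthonormal bases, at the price of finite smoothness in the compactly supported case. These are existence theorems, and the constants are not optimized.

### 1.3. Method

Both constructions start from a discontinuous basis of Haar–Alpert type [Al] and deform it by local unitary operators.

For Theorem A, we first perturb the Haar projections into band-limited ones. This gives very wide frequency bands. We then prove that a band with a localized orthonormal basis can be cut into two such bands near any interior frequency. After a division of $M$ into large cells, few states are affected by the cell boundaries, and these can be absorbed by interior states near the cutting frequency. This step is inspired by absorption arguments in operator theory such as Berg's technique [Be]. A related problem for periodic operators is treated by other means in [CGLM].

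For Theorems B and C, we rotate each Haar space onto a smoother one by the direct rotation of Davis and Kahan [DK]. We then approximate the rotation by finitely many layers of strictly local unitaries, in a norm that records the action on smooth functions. The view of wavelet transforms as circuits of local unitaries appears in Evenbly and White [EW].

## 2. Preliminaries

In this section $X$ is either $M$ or the metric space of Theorem C. Projections are orthogonal. Norms without subscripts are $L^2$ norms or $L^2$ operator norms.

### 2.1. Local operators

An operator $T$ has *propagation* $s$ if $\mathbf 1_AT\mathbf 1_{A'}=0$ whenever $\operatorname{dist}(A,A')>s$. Propagations add under composition.

Write $\operatorname{ad}_\rho T=\rho T-T\rho$. We call $T$ *$t$-local* if
$$\|\operatorname{ad}_\rho^nT\|\le C_n\qquad(n=0,1,2,\dots)$$
for all bounded real functions $\rho$ with Lipschitz constant at most $1/t$.

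Such terms always refer to families whose constants are independent of $t$. The constants in a conclusion depend only on those in the hypotheses and on fixed data. Changing $t$ by a bounded factor changes only the constants.

**Lemma 2.1.**

(a) *Sums, products and adjoints of $t$-local operators are $t$-local. A $t$-local operator satisfies $\|\mathbf 1_AT\mathbf 1_{A'}\|\le C_n(t/\operatorname{dist}(A,A'))^n$.*

(b) *If $T$ has propagation $Rt$ with $R>0$, then $\|\operatorname{ad}_\rho^nT\|\le(8R)^n\|T\|$.*

(c) *Let $T,T'$ be self-adjoint with spectra in a fixed compact interval $I$, and let $\varphi\in C^\infty(I)$. Then $\|\varphi(T)-\varphi(T')\|\le C_\varphi\|T-T'\|$. If $T$ is $t$-local, then*
$$\|\operatorname{ad}_\rho^n\varphi(T)\|\le C_n\|\varphi\|_{C^{n+2}(I)}.$$

*Proof.* (a) The first claim is the Leibniz rule. For the second, take $\rho=\min(\operatorname{dist}(\cdot,A'),\operatorname{dist}(A,A'))/t$. Then
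$$\mathbf 1_A(\operatorname{ad}^n_\rho T)\mathbf 1_{A'}=(\operatorname{dist}(A,A')/t)^n\,\mathbf 1_AT\mathbf 1_{A'}.$$

(b) Let $\rho'=2R\lfloor\rho/(2R)\rfloor$. The operator $T$ is block tridiagonal with respect to the level sets of $\rho'$, so $\|[\rho',T]\|\le4R\|T\|$. Also $\|[\rho-\rho',T]\|\le4R\|T\|$. Since $[\rho,T]$ again has propagation $Rt$, we can iterate.

(c) Extend $\varphi$ to a compactly supported function with comparable $C^{n+2}$ norm, and write $\varphi(T)=(2\pi)^{-1}\int\hat\varphi(s)e^{isT}ds$. Duhamel's formula gives $\|e^{isT}-e^{isT'}\|\le|s|\,\|T-T'\|$ and
$$[\rho,e^{isT}]=i\int_0^se^{iuT}[\rho,T]e^{i(s-u)T}du.$$
By induction, $\|\operatorname{ad}^n_\rho e^{isT}\|\le C_n(1+|s|)^n$. Integrate these bounds against $|\hat\varphi|$. ∎

### 2.2. Cubes and Haar spaces

By Christ's theorem [Ch, Theorem 11], there are $\delta_0\in(0,1)$, $\theta>0$, and families $\mathcal D_j$ of open sets, called cubes, with the following properties. Each $\mathcal D_j$ partitions $X$ up to a null set, and $\mathcal D_{j+1}$ refines $\mathcal D_j$. With $\ell_j=\delta_0^j$, every $Q\in\mathcal D_j$ satisfies $B(x_Q,c_0\ell_j)\subset Q\subset B(x_Q,C\ell_j)$ and
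$$\mu\{x\in Q:\operatorname{dist}(x,X\setminus Q)\le\tau\ell_j\}\le C\tau^\theta\mu(Q)\qquad(\tau>0).\tag{2.1}$$

We attach a finite-dimensional space $\mathcal H(Q)\subset L^2(Q)$ to each cube, in one of two ways.

- **Metric case.** Put $r=1$, and let $\mathcal H(Q)$ consist of the constants on $Q$.
- **Manifold case.** Fix an integer $r\ge1$ and a finite atlas that trivializes $\mathcal E$. We use only generations $j\ge j_0$, where $j_0$ is so large that each cube of $\mathcal D_{j_0}$ lies well inside a chart. The descendants of such a cube use the same chart. Let $\mathcal H(Q)$ consist of the sections over $Q$ that are polynomials of degree less than $r$ in this chart.

In the manifold case, each cube lies between two coordinate balls with radii comparable to $\ell_j$. By equivalence of norms on polynomials, we have in both cases
$$\|f\|_\infty\le C\mu(Q)^{-1/2}\|f\|\qquad(f\in\mathcal H(Q)).\tag{2.2}$$
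Let $E_j$ be the projection onto $\mathcal H_j=\bigoplus_{Q\in\mathcal D_j}\mathcal H(Q)$. These spaces increase with $j$. The operator $E_j$ acts cube by cube, and by (2.2) it is uniformly bounded on $L^\infty$.

## 3. Proof of Theorem A

In this section $X=M$, $r=1$ and $0<t\le1$.

### 3.1. Localized bases

A family of sections $(e_i)$ with centres $(x_i)$ is *$t$-localized* if each ball of radius $t$ contains at most $C$ centres, counted with multiplicity, and
$$\big\|(1+\operatorname{dist}(\cdot,x_i)/t)^Ne_i\big\|\le C_N\qquad\text{for all }N.$$
A projection is *$t$-free* if its range has a $t$-localized orthonormal basis.

**Lemma 3.1.**

(a) *Let $(e_i)$ and $(e_i')$ be $t$-localized with the same centres. Then*
$$|\langle e_i,e'_k\rangle|\le C_N(1+\operatorname{dist}(x_i,x_k)/t)^{-N},\qquad \sum_i|\langle f,e_i\rangle|^2\le C\|f\|^2,$$
*and $\sum_i\langle\cdot,e_i\rangle e_i'$ is $t$-local. In particular, $t$-free projections are $t$-local.*

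(b) *A $t$-local operator maps $t$-localized families to $t$-localized families with the same centres.*

(c) *If $P$ is $t$-free and $P'$ is a $t$-local projection with $\|P-P'\|\le\frac12$, then $P'$ is $t$-free.*

*Proof.* (a) The first bound follows from the triangle and Cauchy–Schwarz inequalities. Schur's test then bounds the Gram matrices. This gives the second bound and the boundedness of $T=\sum\langle\cdot,e_i\rangle e_i'$. With $\rho_i=\rho-\rho(x_i)$,
$$[\rho,T]=\sum\langle\cdot,e_i\rangle\rho_ie_i'-\sum\langle\cdot,\rho_ie_i\rangle e_i'.$$
Both terms have the same form as $T$, so we can iterate.

(b) Use $\rho^NT=\sum_k\binom Nk(\operatorname{ad}^k_\rho T)\rho^{N-k}$ with $\rho=1+\operatorname{dist}(\cdot,x_i)/t$.

(c) On $\operatorname{ran}P$ we have $\frac12\le PP'P\le1$. Take a smooth $\varphi$ with $\varphi(0)=0$ and $\varphi(x)=x^{-1/2}$ on $[\frac12,1]$. Then $T=P'\varphi(PP'P)$ is $t$-local and $T^*T=P$. Since $P$ and $P'$ have the same finite rank, $T$ maps $\operatorname{ran}P$ isometrically onto $\operatorname{ran}P'$. Apply (b). ∎

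The next lemma turns approximate spectral localization into exact spectral localization.

**Lemma 3.2.** *Let $P_0,u,v$ be $t$-local, where $P_0$ is a projection, $0\le u,v\le1$ and $uv=0$. Suppose that*
$$\|(1-P_0)u\|\le\tfrac1{32},\qquad\|P_0v\|\le\tfrac1{32}.$$
*Then there is a $t$-local projection $P$ with $\|P-P_0\|\le\frac14$ that is the identity on $\ker(1-u)$ and vanishes on $\ker(1-v)$. It also vanishes on the common kernel of $P_0,u,v$.*

*Proof.* Put $w=1-u-v$, so that $0\le w\le1$. Put
$$Z=wP_0w+2u-u^2,\qquad e=(1-P_0)u-P_0v.$$
From $P_0w=P_0-u+e$ and $wu=u-u^2$ we obtain $Z-P_0=e^*+we$. Hence $\|Z-P_0\|\le\frac18$, and the spectrum of $Z$ lies within $\frac18$ of $\{0,1\}$.

Therefore $P=\mathbf 1_{(1/2,\infty)}(Z)$ is a fixed smooth function of $Z$. It is $t$-local, and $\|P-Z\|\le\frac18$. Finally, $Z$ is the identity on $\ker(1-u)$ and vanishes on the other two subspaces. ∎

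**Lemma 3.3.** *If $g\in C_c^\infty(\mathbb R)$ is even, then $g(tD)$ is $t$-local and uniformly bounded on $L^\infty$. If $(e_i)$ is $t$-localized and lies in $\operatorname{ran}\Pi_{C/t}$, then*
$$|\nabla^le_i(x)|\le C_{l,N}\,t^{-l-d/2}(1+\operatorname{dist}(x,x_i)/t)^{-N}.$$

*Proof.* We have $g(tD)=(2\pi)^{-1}\int\hat g(s)\cos(stD)\,ds$. By the finite speed of the wave equation, $\cos(stD)$ has propagation $|s|t$. So $g(tD)$ is $t$-local by Lemma 2.1(b). The same applies to $(t^2L)^kg(tD)$.

The interior elliptic estimate and the Sobolev inequality, rescaled to $B(x,t)$, give
$$t^{l+d/2}|\nabla^lf(x)|\le C_l\sum_{k=0}^{l+d}\|(t^2L)^kf\|_{L^2(B(x,t))}.\tag{3.1}$$
For the $L^\infty$ bound, apply (3.1) to $g(tD)f$, split $f$ over dyadic annuli about $x$, and use Lemma 2.1(a). For the last claim, choose $g=1$ on $[0,C]$. The family $(t^2L)^ke_i=(t^2L)^kg(tD)e_i$ is $t$-localized, and (3.1) applies. ∎

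### 3.2. Wide bands

**Proposition 3.4.** *There are $0<\alpha<\beta$ such that for all large $j$ there is an $\ell_j$-local projection $P_j$ with*
$$\|P_j-E_j\|\le\tfrac14,\qquad\Pi_{\alpha/\ell_j}\le P_j\le\Pi_{\beta/\ell_j}.$$

*Proof.* Put $t=\ell_j$ and let $\beta>4\alpha$. Choose smooth functions $u_0,v_0:[0,\infty)\to[0,1]$ such that

- $u_0=1$ on $[0,\alpha]$ and $u_0=0$ on $[2\alpha,\infty)$;
- $v_0=0$ on $[0,\beta/2]$ and $v_0=1$ on $[\beta,\infty)$.

The operators $u=u_0(tD)$, $v=v_0(tD)$ and $E_j$ are $t$-local. Recall that $\|f\|_{H^1}$ is comparable to $\|Df\|+\|f\|$.

The coordinate balls surrounding the cubes of $\mathcal D_j$ have bounded overlap. Poincaré's inequality on these balls gives $\|f-E_jf\|\le Ct\|f\|_{H^1}$. Hence
$$\|(1-E_j)u\|\le C(\alpha+t).$$

Next let $f\in\mathcal H_j$ and $0<\tau<1$. On each cube $Q$, multiply $f$ by $\min(1,\operatorname{dist}(\cdot,M\setminus Q)/(\tau t))$. The result $\tilde f$ is a Lipschitz section with $\|\tilde f\|_{H^1}\le C(\tau t)^{-1}\|f\|$. By (2.1) and (2.2), $\|f-\tilde f\|\le C\tau^{\theta/2}\|f\|$. Since $\|v\tilde f\|\le(2t/\beta)\|D\tilde f\|$, we get
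$$\|E_jv\|=\|vE_j\|\le C\tau^{\theta/2}+C/(\tau\beta).$$
Choose $\alpha$ and $\tau$ small, then $\beta$ large. For large $j$, Lemma 3.2 applies. ∎

### 3.3. Cutting a band

**Proposition 3.5.** *Fix $a>1$. Let $P^\pm$ be projections such that $P^-\le\Pi_{1/t}$, $\Pi_{a/t}\le P^+$, and $P^+-P^-$ is $t$-free. If $t$ is small enough, there is a projection $P$ such that*
$$\Pi_{1/t}\le P\le\Pi_{a/t}$$
*and both $P-P^-$ and $P^+-P$ are $t$-free.*

*Proof.* Let $\mathcal W=\operatorname{ran}(P^+-P^-)$, with $t$-localized orthonormal basis $(e_i)$. We write $P_{\mathcal V}$ for the projection onto a subspace $\mathcal V$. Operators on subspaces are extended by zero when we speak of locality. Moving each centre by less than $t$, we may assume that it lies in a cube of every generation.

Put $\kappa=\sqrt a$. Fix a smooth nondecreasing function $h$ with $h=-3$ on $[0,1]$, $h(\kappa)=0$, and $h=3$ on $[a,\infty)$. The operator $h(tD)$ equals $-3$ on $\operatorname{ran}P^-$ and $3$ on $\ker P^+$, so it preserves $\mathcal W$. Its restriction $H$ to $\mathcal W$ is $t$-local.

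Let $\eta\in(0,\frac12]$ be an absolute constant, to be chosen in Step 5. By Lemma 3.1 we can fix $R\ge1$ with
$$\sup_i\sum_{k:\ \operatorname{dist}(x_i,x_k)>Rt}|\langle He_i,e_k\rangle|\le\eta.\tag{3.2}$$

Let $\Lambda$ be a large constant, to be chosen in Step 3, and let $t$ be small depending on $\Lambda$. We use the generation of cubes whose size $\ell$ satisfies $\Lambda t\le\ell<\Lambda t/\delta_0$. Put
$$I_Q=\{i:x_i\in Q\},\qquad\mathcal W_Q=\operatorname{span}\{e_i:i\in I_Q\},$$
and let $H_Q$ be the compression of $H$ to $\mathcal W_Q$. The constants in Steps 1 and 2 are independent of $\Lambda$.

**Step 1: few indices lie near a boundary.** Let $\partial I_Q$ be the set of $i\in I_Q$ such that $\operatorname{dist}(x_i,x_k)\le Rt$ for some $k\notin I_Q$.

For such an $i$, every point of $B(x_i,t)$ lies within $(R+1)t$ of two different cubes. So almost every such point lies within $(R+1)t$ of the complement of its own cube, which is one of boundedly many cubes near $Q$. The balls $B(x_i,t)$ have bounded overlap and measure at least $ct^d$. By (2.1),
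$$\#\partial I_Q\le CR^\theta\Lambda^{d-\theta}.\tag{3.3}$$

**Step 2: many states lie near the cut.** We claim that for large $\Lambda$ and small $t$,
$$H_Q\text{ has at least }c\Lambda^d\text{ eigenvalues in }[-\tfrac12,\tfrac12].\tag{3.4}$$

Let $\epsilon>0$. Fix a nonzero smooth function $b$ with compact support in the unit ball of $\mathbb R^d$. For $\gamma\to\infty$, the function $\phi(z)=b(z/\gamma)\cos(\kappa z_1)$ satisfies
$$\|(-\Delta_z-\kappa^2)\phi\|=O(\gamma^{-1})\|\phi\|.$$
Take normal coordinates $y$ at a point $x\in M$ and a radially parallel frame of $\mathcal E$. In the variable $z=y/t$, the coefficients of $t^2L$ tend to those of $-\Delta_z$ as $t\to0$. The convergence is uniform for $x\in M$ and $|z|\le\gamma$. Thus we can fix $\gamma=\gamma(\epsilon)$ so that, for small $t$, every ball of radius $\gamma t$ supports a nonzero smooth section $w$ with
$$\|(t^2L-\kappa^2)w\|\le\epsilon\|w\|.\tag{3.5}$$

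For large $\Lambda$, the ball $B_Q=B(x_Q,c_0\ell/2)$ contains at least $c(\Lambda/\gamma)^d$ disjoint balls of radius $\gamma t$. Let $\mathcal N$ be the span of the corresponding sections. Since $L$ does not enlarge supports, (3.5) holds for all $w\in\mathcal N$.

Both $|h(\xi)|$ and the indicator of $[0,\infty)\setminus(1,a]$ are at most $C|\xi^2-\kappa^2|$. Moreover $\mathcal W\supset\operatorname{ran}(\Pi_{a/t}-\Pi_{1/t})$. So the spectral theorem gives
$$\|h(tD)w\|+\|w-P_{\mathcal W}w\|\le C\epsilon\|w\|\qquad(w\in\mathcal N).$$

For $i\notin I_Q$ we have $\operatorname{dist}(x_i,B_Q)\ge c_0\Lambda t/2$. Hence the family $(\Lambda\mathbf 1_{B_Q}e_i)_{i\notin I_Q}$ is $t$-localized, uniformly in $\Lambda$. By Lemma 3.1(a), the vector $w'=P_{\mathcal W_Q}w$ satisfies $\|P_{\mathcal W}w-w'\|\le C\Lambda^{-1}\|w\|$. Since $\|H_Qw'\|\le\|h(tD)w\|+3\|w-w'\|$, we obtain
$$\|w-w'\|+\|H_Qw'\|\le C(\epsilon+\Lambda^{-1})\|w\|,$$
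with $C$ independent of $\epsilon$.

Fix $\epsilon$ small. For large $\Lambda$, the map $w\mapsto w'$ is injective on $\mathcal N$ and $\|H_Qw'\|\le\frac12\|w'\|$. The min–max principle for $H_Q^2$ proves (3.4).

**Step 3: interior states and a small remainder.** Partition $[-3,3]$ into $n=\lceil6/\eta\rceil$ intervals of length at most $\eta$. Obtain $\widetilde H_Q$ from $H_Q$ by replacing each eigenvalue with the midpoint of its interval.

In each eigenspace of $\widetilde H_Q$, take the subspace of vectors orthogonal to all $e_i$ with $i\in\partial I_Q$. Let $\mathcal B_Q$ be the sum of these subspaces. Write
$$\mathcal B_Q=\mathcal B_Q^-\oplus\mathcal B_Q^0\oplus\mathcal B_Q^+$$
according as the eigenvalue lies in $(-\infty,-1)$, $[-1,1]$ or $(1,\infty)$. Put $\mathcal R_Q=\mathcal W_Q\ominus\mathcal B_Q$. By (3.4),
$$\dim\mathcal R_Q\le n\,\#\partial I_Q,\qquad\dim\mathcal B^0_Q\ge c\Lambda^d-n\,\#\partial I_Q.$$
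By (3.3) we can now fix $\Lambda$ so large that $\dim\mathcal R_Q\le\dim\mathcal B_Q^0$ for every $Q$.

Let $\mathcal B,\mathcal B^\pm,\mathcal B^0,\mathcal R,\widetilde H$ denote the direct sums over $Q$. Choose an isometry $Y:\mathcal R\to\mathcal B^0$ that maps each $\mathcal R_Q$ into $\mathcal B^0_Q$.

Since $\Lambda$ is now fixed, the spaces $\mathcal W_Q$ have bounded dimension. Any orthonormal sets chosen in these spaces together form a $t$-localized family with centres $x_Q$. Hence the projections onto $\mathcal B^\pm,\mathcal B^0,\mathcal R$ are $t$-free, and $Y$ is $t$-local by Lemma 3.1(a).

If $f\in\mathcal B$, then $(H-\bigoplus H_Q)f$ involves only matrix entries with $\operatorname{dist}(x_i,x_k)>Rt$. By (3.2) and Schur's test its norm is at most $\eta\|f\|$. Therefore $\|(H-\widetilde H)P_{\mathcal B}\|\le2\eta$. Since $\widetilde H$ preserves $\mathcal B$, this also gives $\|P_{\mathcal B}HP_{\mathcal R}\|\le2\eta$.

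Let $H_{\mathcal R}$ be the compression of $H$ to $\mathcal R$. We have shown that
$$H'=\widetilde H|_{\mathcal B}\oplus H_{\mathcal R}\qquad\text{satisfies}\qquad\|H-H'\|\le4\eta.\tag{3.6}$$

**Step 4: absorbing the remainder.** Fix a smooth real function $\vartheta$ equal to $0$ on $(-\infty,-1]$ and to $\pi/2$ on $[1,\infty)$. On $\mathcal R$ put $\mathsf c=\cos\vartheta(H_{\mathcal R})$ and $\mathsf s=\sin\vartheta(H_{\mathcal R})$. Define a unitary operator $U$ on $\mathcal W$ by
$$Uf=\mathsf cf+Y\mathsf sf,\qquad UYf=-\mathsf sf+Y\mathsf cf\qquad(f\in\mathcal R),$$
and by $U=1$ on the orthogonal complement of $\mathcal R\oplus Y\mathcal R$ in $\mathcal W$. It is $t$-local by Lemma 2.1.

Let $P_0$ be the projection onto $U(\mathcal B^-\oplus\mathcal R)$. Then $P_{\mathcal W}-P_0$ is the projection onto $U(\mathcal B^0\oplus\mathcal B^+)$. Both are $t$-free by Lemma 3.1(b). We claim that, on $\mathcal W$,
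$$\mathbf 1_{(-\infty,-1)}(H')\le P_0\le\mathbf 1_{(-\infty,1]}(H').\tag{3.7}$$
The first inequality holds because $U$ fixes $\mathcal B^-$ and the spectral subspace of $H_{\mathcal R}$ for $(-\infty,-1)$. The second holds because $\mathcal B^-$, $\mathsf c\mathcal R$ and $Y\mathcal R\subset\mathcal B^0$ all lie in the spectral subspace of $H'$ for $(-\infty,1]$.

**Step 5: making the cut exact.** Fix a smooth $u_0:\mathbb R\to[0,1]$ with $u_0(-3)=1$ and $u_0=0$ on $[-2,\infty)$. By (3.7), on $\mathcal W$ we have
$$(1-P_0)u_0(H')=0,\qquad P_0u_0(-H')=0.$$
By (3.6) and Lemma 2.1(c), the operators $P_0$, $u=u_0(H)$ and $v=u_0(-H)$ satisfy the hypotheses of Lemma 3.2 if $\eta$ is a small enough absolute constant.

We obtain a $t$-local projection $P_1\le P_{\mathcal W}$ with $\|P_1-P_0\|\le\frac14$. It is the identity on $\ker(H+3)$ and vanishes on $\ker(H-3)$. These kernels contain $\operatorname{ran}(\Pi_{1/t}-P^-)$ and $\operatorname{ran}(P^+-\Pi_{a/t})$ respectively. By Lemma 3.1(c), both $P_1$ and $P_{\mathcal W}-P_1$ are $t$-free. Thus $P=P^-+P_1$ has the required properties. ∎

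### 3.4. Completion of the proof

We construct projections $F_n$, $n\ge0$, such that, with $F_{-1}=0$,
$$\Pi_{a^n}\le F_n\le\Pi_{a^{n+1}},\qquad F_n-F_{n-1}\text{ is }a^{-n}\text{-free}.\tag{3.8}$$

Take $\alpha,\beta,P_j$ from Proposition 3.4, and fix $m$ with $\delta_0^{-m}\alpha\ge a^2\beta$. For large $i$, let $n_i$ be the least integer with $a^{n_i}\ge\beta/\ell_{im}$. Then
$$P_{im}\le\Pi_{a^{n_i}}\le\Pi_{a^{n_i+1}}\le P_{(i+1)m},$$
and the differences $n_{i+1}-n_i$ are positive and bounded.

The projection $E_{(i+1)m}-E_{im}$ is a direct sum of projections of bounded rank on the cubes of $\mathcal D_{im}$, so it is $\ell_{im}$-free. The projection $P_{(i+1)m}-P_{im}$ is $\ell_{im}$-local and lies within $\frac12$ of it. So it too is $\ell_{im}$-free.

Apply Proposition 3.5 to the pair $(P_{im},P_{(i+1)m})$ with $t=a^{-n_i}$, and call the result $F_{n_i}$. The orthogonal sum
$$F_{n_{i+1}}-F_{n_i}=(F_{n_{i+1}}-P_{(i+1)m})+(P_{(i+1)m}-F_{n_i})$$
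is $a^{-n_i}$-free.

For $n=n_i+1,\dots,n_{i+1}-1$ in turn, apply Proposition 3.5 to the pair $(F_{n-1},F_{n_{i+1}})$ with $t=a^{-n}$, and call the result $F_n$. The number of successive applications is bounded. So the constants remain uniform, and the construction works for all $i\ge i_0$, where we may assume $n_{i_0}\ge1$.

For $0\le n<n_{i_0}$, put $F_n=\Pi_{a^n}$. These finitely many levels affect only the constants. This proves (3.8).

The $F_n$ increase strongly to the identity. Let $(\psi_{j,i})_i$ be an $a^{-j}$-localized orthonormal basis of $\operatorname{ran}(F_j-F_{j-1})$. Property 1 of Theorem A follows from (3.8), and property 2 from Lemma 3.3. ∎

## 4. Proof of Corollary D

Take $a^2=1+\varepsilon$. List the basis of Theorem A by increasing level as $p_1,p_2,\dots$. At level $0$, use eigensections in increasing order.

If $p_n$ has level $j\ge1$, then $n>\operatorname{rank}F_{j-1}\ge\operatorname{rank}\Pi_{a^{j-1}}$. Hence $\lambda_n>a^{j-1}$, and so $p_n\in\operatorname{ran}\Pi_{a^2\lambda_n}$.

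Let $S_n$ be the projection onto the span of $p_1,\dots,p_n$, where $p_n$ has level $j\ge3$. Choose an even smooth $g$ with $g=1$ on $[0,a^{-2}]$ and $g=0$ on $[a^{-1},\infty)$. Put $\Gamma=g(a^{-j}D)$. By (3.8), $S_n\Gamma=\Gamma$ and $F_{j-3}(1-\Gamma)=0$. Therefore
$$S_n=\Gamma+(S_n-F_{j-3})(1-\Gamma).$$
The projection $S_n-F_{j-3}$ involves only three levels. By Theorem A its kernel is bounded by $Ca^{jd}(1+a^j\operatorname{dist}(x,y))^{-d-1}$.

Together with Lemma 3.3, this shows that the $S_n$ are uniformly bounded on $L^\infty$. By duality and interpolation they are uniformly bounded on every $L^p$, $1\le p\le\infty$. For a finite combination $f$ of eigensections we have $S_nf=f$ for large $n$. Such $f$ are dense in the spaces concerned, so $(p_n)$ is a Schauder basis.

For sharpness, let $L$ be the Laplace–Beltrami operator. We use Hörmander's asymptotics [Hö]. As $\nu\to\infty$, one has $\operatorname{rank}\Pi_\nu\sim c_M\nu^d$ and
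$$\nu^{-d}\,\Pi_\nu\big(x,\exp_x(z/\nu)\big)\longrightarrow k(z):=(2\pi)^{-d}\int_{|\xi|\le1}e^{iz\cdot\xi}d\xi,$$
uniformly for $x\in M$ and bounded $z$.

Suppose that $(p_n)$ is orthonormal and $p_n\in\operatorname{ran}\Pi_{(1+o(1))\lambda_n}$. Then $S_n\le\Pi_\nu$ for some $\nu=(1+o(1))\lambda_n$, and
$$\iint|\Pi_\nu(x,y)-S_n(x,y)|^2\,dx\,dy=\operatorname{rank}\Pi_\nu-n=o(\nu^d).$$
Fix $R$. By Cauchy–Schwarz, the integral of $|\Pi_\nu-S_n|$ over $\{\operatorname{dist}(x,y)\le R/\nu\}$ tends to $0$. Hence
$$\liminf_n\ \sup_x\int|S_n(x,y)|\,dy\ge\int_{|z|\le R}|k(z)|\,dz.$$
The function $k$ is not integrable, because its Fourier transform is discontinuous. Letting $R\to\infty$ shows that the $S_n$ are unbounded on $C(M)$. So $(p_n)$ is not a Schauder basis. ∎

## 5. Proof of Theorems B and C

We treat the two cases of §2.2 together.

- In the metric case, $\mathcal C$ is the space of bounded Lipschitz functions and $|g|_{\mathcal C}$ is the Lipschitz constant. All operators below preserve real functions.
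- In the manifold case, put $r=k+1$ and $\sigma=k+\frac12$. Let $\mathcal C=C^r(M;\mathcal E)$ and $|g|_{\mathcal C}=\|g\|_{C^r}$.

In both cases $0<\sigma<r$. We measure smoothness at scale $t$ by the $K$-functional
$$N_t(f)=\inf_{g\in\mathcal C}\big(\|f-g\|_\infty+t^r|g|_{\mathcal C}\big).$$
This is a seminorm, it increases with $t$, and $N_t(f)\le\|f\|_\infty$.

### 5.1. A smooth right inverse

**Lemma 5.1.** *Let $t=\ell_j$. For $f\in L^\infty$,*
$$\|f-E_jf\|_\infty\le CN_t(f).\tag{5.1}$$
*There is an operator $J$ with $\|J\|\le C$ and propagation $Ct$ such that $J=JE_j$ and $E_jJ=E_j$. For $f\in L^2\cap L^\infty$ it satisfies $Jf\in\mathcal C$ and*
$$\|Jf-f\|_\infty+t^r|Jf|_{\mathcal C}\le CN_t(f).\tag{5.2}$$

*Proof.* For $g\in\mathcal C$, Taylor's formula or the Lipschitz condition gives $\|g-E_jg\|_\infty\le Ct^r|g|_{\mathcal C}$. Since $E_j$ is bounded on $L^\infty$, (5.1) follows.

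There is a linear map $S:L^\infty\to\mathcal C$ that enlarges supports by at most $Ct$ and satisfies
$$\|Sf\|_\infty+t^r|Sf|_{\mathcal C}\le C\|f\|_\infty,\qquad\|Sg-g\|_\infty+t^r|Sg|_{\mathcal C}\le Ct^r|g|_{\mathcal C}.$$
In the manifold case, use a fixed partition of unity and mollify at scale $t$ in charts, with a compactly supported kernel whose moments of orders $1,\dots,r-1$ vanish.

In the metric case, put $Sf=\sum_Qf_Q\chi_Q$. Here $f_Q$ is the mean of $f$ on $Q\in\mathcal D_j$, and $(\chi_Q)$ is a $C/t$-Lipschitz partition of unity with $\operatorname{supp}\chi_Q\subset B(x_Q,Ct)$. To bound the Lipschitz constant of $Sg$, subtract the constant $g(x)$ from $g$ when $\operatorname{dist}(x,y)\le t$, and use the bound on $Sg-g$ otherwise.

The two estimates for $S$ imply (5.2) with $S$ in place of $J$.

Next choose bump functions $0\le b_Q\le1$, supported in $B(x_Q,c_0t/2)$ and equal to $1$ on $B(x_Q,c_0t/4)$, with $t^r|b_Q|_{\mathcal C}\le C$. We have $\langle b_Qf,f\rangle\ge c\|f\|^2$ on $\mathcal H(Q)$. So the map $M_Qf=E_j(b_Qf)$ has a uniformly bounded inverse on $\mathcal H(Q)$. Put
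$$\Phi f=\sum_Qb_Q\,M_Q^{-1}(\mathbf 1_QE_jf).$$
Then $E_j\Phi=E_j$ and $\|\Phi f\|_\infty+t^r|\Phi f|_{\mathcal C}\le C\|f\|_\infty$.

Define $J=(S+\Phi(1-S))E_j$. The two identities and the propagation bound are immediate. Estimate (5.2) follows from the bounds on $S$ and $\Phi$ together with (5.1), which also gives $N_t(E_jf)\le CN_t(f)$. Finally, $J$ is $L^2$-bounded on each $\mathcal H(Q)$ by (2.2), and the images have supports of bounded overlap. So $\|J\|\le C$. ∎

### 5.2. A local unitary that smooths

**Proposition 5.2.** *Let $m$ be large enough and put $\delta=\delta_0^m$. There are unitary operators $U_j$ on $L^2$ and a constant $C'$, independent of $j$, such that with $t=\ell_j$:*

1. *$U_j\mathcal H_{j+m}=\mathcal H_{j+m}$, and $U_j$ has propagation $C't$;*
2. *$\|U_jf-f\|_\infty\le C'N_t(f)$ for $f\in L^2\cap L^\infty$;*
3. *$N_{\delta t}(U_jf)\le\delta^\sigma N_t(f)$ for $f\in\mathcal H_j\cap L^\infty$.*

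*Proof.* In this proof, constants denoted by $C$ are independent of both $j$ and $m$. Write $E=E_j$ and $E'=E_{j+m}$.

For a bounded operator $T$ on $L^2$, put
$$\|T\|_*=\|T\|+\inf\big\{c\ge0:\ \|Tf\|_\infty\le cN_t(f)\text{ for all }f\in L^2\cap L^\infty\big\}.$$
Since $N_t(f)\le\|f\|_\infty$, the operators with $\|T\|_*<\infty$ form a Banach algebra. Left multiplication by an operator bounded in both the $L^2$ and sup norms is bounded on this algebra. We adjoin a unit when taking exponentials.

**Step 1: the operator $K$.** Put $K=(E'-E)J$. It has propagation $Ct$ and satisfies $K=KE$ and $EK=0$. Since $Kf=(E'-E)(Jf-Ef)$, Lemma 5.1 gives $\|K\|_*\le C$.

The adjoint $K^*$ takes values in $\mathcal H_j$ and has propagation $Ct$. By (2.2) and doubling, it is bounded in the sup norm. Since $K^*=K^*(1-E)$, (5.1) gives $\|K^*\|_*\le C$.

Let $G=K^*K$. It is $t$-local, commutes with $E$, and has spectrum in a fixed interval $I=[0,C]$. We claim that for a fixed integer $q$ and all $\varphi\in C^\infty(I)$,
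$$\|\varphi(G)Ef\|_\infty\le C\|\varphi\|_{C^q(I)}\|f\|_\infty.\tag{5.3}$$
Indeed, by (2.2) the supremum over a cube $Q\in\mathcal D_j$ is at most $C\mu(Q)^{-1/2}\|\mathbf 1_Q\varphi(G)f\|$. Split $f$ over the annuli of radii $2^it$ about $x_Q$. By Lemma 2.1, the $i$-th annulus contributes at most
$$C_n\|\varphi\|_{C^{n+2}}\,2^{-in}\big(\mu(B(x_Q,2^it))/\mu(Q)\big)^{1/2}\|f\|_\infty.$$
By doubling this is summable for large $n$, which proves (5.3).

Now $\varphi(G)K^*=\varphi(G)EK^*$. Also $K\varphi(G)=\varphi(0)K+K\varphi_1(G)K^*K$, where $\varphi_1(x)=(\varphi(x)-\varphi(0))/x$. Hence
$$\|K\varphi(G)\|_*+\|\varphi(G)K^*\|_*\le C\|\varphi\|_{C^{q+1}(I)}.\tag{5.4}$$

**Step 2: rotating $\mathcal H_j$ onto the graph of $K$.** Take $\varphi(x)=\arctan(\sqrt x)/\sqrt x$, which is smooth on $I$. Put
$$A=K\varphi(G)-\varphi(G)K^*,\qquad\Theta=\arctan\sqrt G.$$
For $f\in\mathcal H_j$ we have $Af=K\varphi(G)f$ and $A^2f=-\Theta^2f$. Summing the exponential series gives
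$$e^Af=(\cos\Theta)f+K\varphi(G)\frac{\sin\Theta}{\Theta}f=(1+K)f',\qquad f':=(1+G)^{-1/2}f\in\mathcal H_j.$$
Since $EJf'=f'$, this says that $e^Af=E'Jf'$.

Suppose that $f$ is also bounded. We have $f'-f=\varphi_2(G)K^*Kf$ for a fixed smooth $\varphi_2$, so $N_t(f')\le CN_t(f)$. Apply (5.1) at scale $\delta t$, and then (5.2):
$$N_{\delta t}(e^Af)\le CN_{\delta t}(Jf')\le C(\delta t)^r|Jf'|_{\mathcal C}\le C\delta^rN_t(f).\tag{5.5}$$

**Step 3: finite propagation.** By (5.4) and the Weierstrass theorem in $C^{q+1}(I)$, there is a real polynomial $p$ such that $Z=Kp(G)$ satisfies
$$\|e^{Z-Z^*}-e^A\|_*\le\delta^r/2.$$
The polynomial depends on $m$ but not on $j$. The operator $Z=(E'-E)ZE$ has propagation $Rt$, with $R$ independent of $j$.

Let $Q^+$ be the closed $Rt$-neighbourhood of $Q\in\mathcal D_j$. By doubling, we can colour $\mathcal D_j$ with a bounded number of colours so that the sets $Q^+$ of any one colour are disjoint. Let $\Omega_c$ be the union of the cubes of colour $c$, and put
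$$A_c=\mathbf 1_{\Omega_c}Z-Z^*\mathbf 1_{\Omega_c}.$$
These operators are skew-adjoint, and their sum is $Z-Z^*$.

Multiplication by $\mathbf 1_{\Omega_c}$ commutes with $E$ and $E'$. Hence $A_c=E'A_cE'$ and $Z^*\mathbf 1_{\Omega_c}=Z^*\mathbf 1_{\Omega_c}(1-E)$. By (5.1) and (5.4), the number $b=\sum_c\|A_c\|_*$ is bounded independently of $j$.

Each $A_c$ is a direct sum of operators acting on the spaces $L^2(Q^+)$ with $Q$ of colour $c$. So, for every real $s$, the unitary $e^{sA_c}$ has propagation $(2R+C)t$ and preserves $\mathcal H_{j+m}$. Put
$$U_j=\Big(\prod_ce^{A_c/n}\Big)^n.$$
Comparison of power series gives
$$\Big\|\prod_ce^{A_c/n}-e^{(Z-Z^*)/n}\Big\|_*\le(b/n)^2e^{b/n}.$$
Telescoping gives the Lie–Trotter bound $\|U_j-e^{Z-Z^*}\|_*\le b^2e^b/n$. Choose $n$, independent of $j$, so that $\|U_j-e^A\|_*\le\delta^r$.

Properties 1 and 2 now hold. By (5.5), $N_{\delta t}(U_jf)\le(C+1)\delta^rN_t(f)$ on $\mathcal H_j\cap L^\infty$. Since $C$ is independent of $m$ and $\sigma<r$, property 3 holds for large $m$. ∎

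### 5.3. The wavelets

Fix $m$ as in Proposition 5.2. From now on, constants may depend on it. Keep only the generations divisible by $m$, and relabel them so that generation $j$ has scale $t_j=\delta^j$. Then $U_j$ preserves $\mathcal H_{j+1}$.

**The infinite product.** Let $f\in\mathcal H_j$ have bounded support. Define $f_j=f$ and $f_{n+1}=U_nf_n\in\mathcal H_{n+1}$ for $n\ge j$. Proposition 5.2 gives
$$N_{t_n}(f_n)\le\delta^{\sigma(n-j)}N_{t_j}(f),\qquad\|f_{n+1}-f_n\|_\infty\le C\delta^{\sigma(n-j)}N_{t_j}(f).$$
Since $\sum_{n\ge j}t_n\le Ct_j$, every $f_n$ is supported within distance $Ct_j$ of $\operatorname{supp}f$. So $f_n$ converges, in the sup norm and in $L^2$, to a limit $T_jf$ with the same support bound. It satisfies
$$\|T_jf-f\|_\infty\le CN_{t_j}(f),\qquad N_\tau(T_jf)\le C(\tau/t_j)^\sigma\|f\|_\infty\quad(\tau>0).\tag{5.6}$$
For the second bound with $t_{n+1}<\tau\le t_n\le t_j$, compare $T_jf$ with $f_n$. For $\tau>t_j$, use $N_\tau\le\|\cdot\|_\infty$.

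The map $T_j$ extends to an isometry of $\mathcal H_j$ into $L^2$, and $T_j=T_{j+1}U_j$ on $\mathcal H_j$. Put $V_j=T_j\mathcal H_j$. Since $U_j$ maps $\mathcal H_{j+1}$ unitarily onto itself,
$$V_{j+1}=V_j\oplus T_{j+1}U_j(\mathcal H_{j+1}\ominus\mathcal H_j).$$

Choose an orthonormal basis $(h_{j,i})_i$ of $\mathcal H_{j+1}\ominus\mathcal H_j$ in which each element is supported in a single cube $Q\in\mathcal D_j$. There are boundedly many elements per cube, and $\|h_{j,i}\|_\infty\le C\mu(Q)^{-1/2}$. Define
$$\psi_{j,i}=T_{j+1}U_jh_{j,i},\qquad x_{j,i}=x_Q.$$
These form an orthonormal basis of $V_{j+1}\ominus V_j$. Each $\psi=\psi_{j,i}$ is supported in $B(x_Q,Ct_j)$ and satisfies
$$\|\psi\|_\infty\le C\mu(Q)^{-1/2},\qquad N_\tau(\psi)\le C\mu(Q)^{-1/2}(\tau/t_j)^\sigma.\tag{5.7}$$

**Regularity.** By (5.7), $\psi$ is a limit in $L^\infty$ of elements of $\mathcal C$. Since balls have positive measure, it has a continuous representative.

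In the metric case we have $|\psi(x)-\psi(y)|\le2N_{\operatorname{dist}(x,y)}(\psi)$. This gives the Hölder bound of Theorem C.

In the manifold case, put $g_j=0$, and for $n>j$ choose $g_n\in\mathcal C$ with
$$\|\psi-g_n\|_\infty+t_n^r\|g_n\|_{C^r}\le Ct_j^{-d/2}\delta^{\sigma(n-j)}.$$
The interpolation inequality $\tau^l\|g\|_{C^l}\le C(\|g\|_\infty+\tau^r\|g\|_{C^r})$, valid for $\tau\le1$ and $l\le r$, gives
$$\|g_{n+1}-g_n\|_{C^l}\le Ct_j^{-l-d/2}\delta^{(\sigma-l)(n-j)}.$$
For $l\le k<\sigma$ this is summable in $n$. So $\psi\in C^k$, with the derivative bounds of Theorem B.

**Cancellation.** Let $g\in\mathcal C$ have bounded support. By (5.1) and (5.6),
$$\|g-T_jE_jg\|_\infty\le Ct_j^r|g|_{\mathcal C}.\tag{5.8}$$
Since $\psi\perp V_j$, we get $|\langle g,\psi\rangle|\le Ct_j^r\mu(Q)^{1/2}|g|_{\mathcal C}$. This is the last estimate of Theorem B.

In the metric case, take $g=\max(0,1-\epsilon\operatorname{dist}(\cdot,\operatorname{supp}\psi))$ and let $\epsilon\to0$. This gives $\int\psi\,d\mu=0$.

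**Completeness.** By (5.8) and the support bound, $T_jE_jg\to g$ in $L^2$ as $j\to\infty$. Such $g$ are dense, so $\bigcup_jV_j$ is dense. It remains to treat the coarse scales.

*Manifold case.* Let $j_1$ be the first generation. Add to level $j_1$ the image under $T_{j_1}$ of an orthonormal basis of $\mathcal H_{j_1}$. These finitely many sections are $C^k$ by the argument above, so they satisfy all the estimates after $C$ is enlarged. Shifting the index by $j_1$ proves Theorem B.

*Bounded metric case.* Start at a generation $j_1$ that consists of the single cube $X$. Since $N_t(1)=0$, (5.6) gives $T_{j_1}1=1$. So $V_{j_1}$ is the space of constants.

*Unbounded metric case.* Fix $x\in X$. By doubling, the balls $B(y,\operatorname{dist}(x,y)/2)$ have measure bounded below as $\operatorname{dist}(x,y)\to\infty$. Hence $\mu(X)=\infty$.

Let $f=T_jf_0\in V_j$. On $B(x,t_j)$, the function $f$ depends only on the restriction of $f_0$ to the cubes meeting $B(x,Ct_j)$. By (2.2) and (5.6),
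$$\|f\|_{L^\infty(B(x,t_j))}\le C\mu(B(x,t_j))^{-1/2}\|f\|.$$
Letting $j\to-\infty$ shows that $\bigcap_jV_j=\{0\}$. So the wavelets form an orthonormal basis. This proves Theorem C for metric spaces.

Finally, by Macías and Segovia [MS], some positive power of any quasi-metric is comparable to a metric. Applying the metric case to that metric proves the last assertion of Theorem C. ∎
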